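\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\usepackage[small]{titlesec}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\mn}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Capa}{\mathrm{Cap}}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\centerline{\bf \large A sharp form of the Calabi-Yau theorem}
\smallskip
\centerline{\bf \large on compact Hermitian manifolds}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
On a compact Hermitian manifold of dimension $n$, we prove that a solution of the complex Monge-Amp\`ere equation with density at most $e^\Lambda$ has volume at least $C^{-1}\Lambda^{2-n}$, and that the exponent is optimal. In particular the positive volume property fails in every dimension $n\geq 3$. We deduce that the equation is solvable, up to scaling, for all densities in $L(\log L)^q$ when $q>n-2$, and that this is false when $q<n-2$.
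\end{abstract}

\section{Introduction}

Fix a compact connected complex manifold $M$ of dimension $n\geq 2$ and a Hermitian form $\omega$ with $\int_M\omega^n=1$. We write $\omega_\vp=\omega+\ddb\vp$. Completing work of Cherrier \cite{Ch}, Tosatti and Weinkove \cite{TW1} proved that each smooth real function $F$ determines exactly one smooth function $\vp$ and one constant $b$ with
\begin{equation}\label{mab}
\omega_\vp^n=e^{F+b}\omega^n,\qquad \omega_\vp>0,\qquad \sup_M\vp=0.
\end{equation}
For closed $\omega$ this is Yau's theorem \cite{Y}. In that case Stokes' formula gives $b=-\log\int_Me^F\omega^n$, so the volume form can be concentrated at will with no loss of volume. Many applications of Yau's theorem depend on this fact. For general $\omega$ the volume $\int_M\omega_\vp^n$ varies with $\vp$, and one would like to know how much of it can be lost. The following theorem answers this question.

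\bigskip
\noindent
{\bf Main Theorem} \, \emph{{\rm (i)} There is a constant $C$, depending only on $(M,\omega)$, with the following property. If $\Lambda\geq 1$ and $\vp$ is a smooth function with
\begin{equation}\label{ma}
\omega_\vp>0,\qquad \omega_\vp^n\leq e^{\Lambda}\omega^n,\qquad \sup_M\vp=0,
\end{equation}
then
$$\frac{1}{C\Lambda^{n-2}}\leq\int_M\omega_\vp^n\leq C\Lambda^{n-2}.$$
{\rm (ii)} For every $n\geq 3$ there is a compact Hermitian manifold of dimension $n$ on which, for every $\Lambda\geq2$, some smooth $\vp$ satisfies \eqref{ma} and
$$\int_M\omega_\vp^n\leq \frac{C(\log\Lambda)^{2n}}{\Lambda^{n-2}}.$$}

The content of (i) is the lower bound. The upper bound is an estimate of the usual Chern-Levine-Nirenberg type. The manifolds in (ii) are torus bundles over an elliptic curve, with metrics that are balanced and Chern-Ricci flat. In terms of the constant $b$, the theorem reads as follows.

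\bigskip
\noindent
{\bf Corollary 1.} \, \emph{If $\int_Me^F\omega^n=1$, then the constant in \eqref{mab} satisfies
$$|b|\leq (n-2)\log\big(1+\sup_MF\big)+C(M,\omega).$$
On the manifolds of part {\rm (ii)}, the lower bound for $b$ fails with any coefficient smaller than $n-2$. In particular, on these manifolds
\begin{equation}\label{zero}
\inf\Big\{\int_M\omega_\vp^n \ :\ \vp\in C^\infty(M),\ \omega_\vp>0\Big\}=0.
\end{equation}}

Indeed, $e^b=\int_M\omega_\vp^n$, and (i) applies with $\Lambda=1+\sup_MF+\max(b,0)$. This gives the estimate when $b\leq 1+\sup_MF$. Otherwise it gives $e^b\leq C(2b)^{n-2}$, so that $b\leq C$. For sharpness, divide the densities in (ii) by their integrals. By (i) the resulting densities are at most $e^{C\Lambda}$.

A lower bound for the volume is needed in order to use mass concentration on non-K\"ahler manifolds, see \cite{TW2}. Guedj and Lu \cite{GL1} studied the infimum in \eqref{zero} and the corresponding supremum, and raised the question of whether they are always positive and finite. These conditions are called the \emph{positive volume property} and the \emph{bounded mass property}. They appear as hypotheses in recent work on the Demailly-P\u{a}un conjecture \cite{DP} and on unbounded solutions of the equation \cite{GL1,BGL,Li}. Both hold on surfaces and in Fujiki's class $\mathcal C$, and further cases are treated in \cite{AGL}. Xia and Zhang \cite{XZ} recently found a manifold without the bounded mass property. To our knowledge, \eqref{zero} gives the first manifolds without the positive volume property.

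The Main Theorem also tells us how singular the right hand side of \eqref{mab} may be. If $\vp$ is an unbounded $\omega$-plurisubharmonic ($\omega$-psh) function, then $\omega_\vp^n$ denotes the non-pluripolar measure of Bedford and Taylor \cite{BT2}, that is, the increasing limit of $1_{\{\vp>-t\}}\,\omega_{\max(\vp,-t)}^n$ as $t\to\infty$.

\bigskip
\noindent
{\bf Corollary 2.} \, \emph{Let $n\geq3$.}

\emph{{\rm (i)} Let $q>n-2$, and let $f\geq 0$ be a measurable function with $0<\int_Mf\log^q(e+f)\,\omega^n<\infty$. Then there are a constant $c>0$ and an $\omega$-psh function $\vp$ with
$$\omega_\vp^n=cf\omega^n.$$
Moreover, $\vp$ is the limit in capacity of smooth solutions of \eqref{mab} whose densities tend to $cf$ in $L^1$.}

\emph{{\rm (ii)} On each manifold of part {\rm (ii)} of the Main Theorem there is a function $f\geq1$ such that $f\log^q(e+f)$ is integrable for all $q<n-2$, but $\omega_\vp^n\geq cf\omega^n$ holds for no $c>0$ and no $\omega$-psh function $\vp$.}

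\bigskip

On a K\"ahler manifold every $L^1$ density is allowed, by a theorem of Guedj and Zeriahi \cite{GZ1}. Part (ii) shows that their theorem does not extend to Hermitian manifolds. For arbitrary $\omega$, the equation had been solved for densities in $L^p$ with $p>1$, and under capacity conditions which cover $q>n$, by Ko\l odziej and Nguyen \cite{KN1,KN2}; see also the estimates in \cite{Bl,DK,GL2,GP}. Those results go through an $L^\infty$ bound for $\vp$, which is not available for $q<n$ even in the K\"ahler case.

We leave open the endpoint $q=n-2$ in Corollary 2, the correct power of $\log\Lambda$ in the Main Theorem, and the sharpness of the upper bound. Since the forms in our examples are not closed, they do not decide the Demailly-P\u{a}un conjecture.

The exponent $n-2$ arises as follows. Truncate $\vp$ at depth $t$, and let $t$ increase. The volume of the truncation changes only through terms containing at most $n-2$ factors of its complex Hessian. On the other hand, each local $(n-2)$-plane which meets a deep sublevel set carries Monge-Amp\`ere mass of order at least $\Lambda^{2-n}$. Once the volume has fallen to this size, very few such planes can meet the deeper sublevel sets. We show that the volume can then change only by a bounded factor.

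\section{Proof of the Main Theorem: the estimate}

In this section $\vp$ satisfies \eqref{ma}. Constants are called \emph{uniform}, and usually denoted by $C$, when they are determined by $(M,\omega)$. Dependence on a further parameter is shown by a subscript. We use the standard fact (see \cite{DK,GZ2}) that there are uniform $\alpha,C>0$ with
\begin{equation}\label{skoda}
\int_Me^{-\alpha\psi}\omega^n\leq C\qquad\textrm{for all $\omega$-psh $\psi$ with $\sup_M\psi=0$.}
\end{equation}

Let $\beta=\ddb|z|^2$ be the Euclidean form, and let $P_r\subset\mathbb C^n$ be the closed polydisc of radius $r$. For a uniform $C_0\geq1$, every point of $M$ is the center of a chart containing $P_3$, on which $C_0^{-1}\beta\leq\omega\leq C_0\beta$ and the first derivatives of the coefficients of $\omega$ are bounded by $C_0$. We only use such charts.

We start from the form of the Alexandrov-Bakelman-Pucci inequality used by B\l ocki \cite{Bl}.

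\begin{lemma}\label{abp}
Let $w$ be smooth on the closed unit ball $B\subset\mathbb C^n$, with $w(0)+\ve\leq\min_{\de B}w$ for some $\ve>0$. Suppose that $(\ddb w)^n\leq A\beta^n$ at every point where $\ddb w\geq0$. Then the set $\{w\leq w(0)+\ve\}$ has Lebesgue measure at least $c_n\ve^{2n}A^{-2}$, where $c_n>0$.
\end{lemma}
\begin{proof}
If $\ell$ is a real linear function of norm less than $\ve$, then $w-\ell$ attains its minimum at an interior point. At that point $Dw=\ell$, $D^2w\geq0$ and $w\leq w(0)+\ve$. Wherever $D^2w\geq 0$ we have $\det D^2w\leq 4^n\det(w_{i\bar j})^2\leq 4^nA^2$. Now apply the area formula to the map $Dw$.
\end{proof}

The next lemma contains our only use of the bound on $\omega_\vp^n$. Its proof uses the Kiselman-Legendre transform, as in the H\"older estimates of \cite{DDG}. What matters here is the dependence on $\Lambda$.

\begin{lemma}\label{modulus}
There is a uniform constant $L$ such that $\vp\geq-L\Lambda$, and
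$$|\vp(x)-\vp(y)|\leq L\qquad\textrm{whenever }\ d_\omega(x,y)\leq e^{-L\Lambda}.$$
\end{lemma}
\begin{proof}
Increasing $\Lambda$ preserves \eqref{ma}, so we may assume that $\Lambda$ exceeds any given uniform constant. In a chart centered at a minimum point of $\vp$, the function $w=\vp+C_0^{-1}|z|^2$ satisfies $\ddb w\leq\omega_\vp$. By Lemma \ref{abp}, the set $\{\vp\leq\inf_M\vp+1\}$ has volume at least $C^{-1}e^{-2\Lambda}$. Then \eqref{skoda} gives $\vp\geq -C\Lambda$.

Put $\tau=1/\Lambda$ and $\delta=e^{-10\Lambda}$, and define
$$\Phi(x)=\inf_{0<r\leq\delta}\Big(\max_{d_\omega(x,y)\leq r}\vp(y)+\tau\log\frac{\delta}{r}\Big).$$
This function is continuous, and $\vp\leq\Phi\leq0$. It is enough to prove that
\begin{equation}\label{goal}
\Phi\leq\vp+C.
\end{equation}
Indeed, for each $x$ there is then a radius $r$ at which the expression in parentheses is at most $\vp(x)+C+1$. This forces $r\geq\delta e^{-(C+1)\Lambda}$, and $\vp\leq\vp(x)+C+1$ on the ball of radius $r$ about $x$.

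We first bound $\Phi-\vp$ on average. In a chart, $u=\vp+C_0|z|^2$ is subharmonic and $|u|\leq C\Lambda$. Let $\tilde u(z)$ be its mean over the ball of radius $\sqrt\delta$ about $z$. If $|h|\leq C\delta$, then $u(z+h)\leq\tilde u(z+h)\leq\tilde u(z)+C\Lambda\sqrt\delta$. By Fubini's theorem, the Lebesgue integral of $\tilde u-u$ over $P_1$ is at most $C\Lambda\sqrt\delta$. Summing over finitely many charts,
\begin{equation}\label{average}
\int_M(\Phi-\vp)\,\omega^n\leq C\Lambda e^{-5\Lambda}.
\end{equation}

Next, in any chart, define on $P_2$ the continuous function
$$\Psi(z)=\inf_{0<r\leq\delta}\Big(\max_{|h|\leq r}\vp(z+h)+r+\tau\log\frac\delta r\Big).$$
Euclidean and Riemannian balls are comparable, so $|\Psi-\Phi|\leq C\tau$. For $|h|\leq1$ and $r=|e^\zeta|<\delta$, the Levi form of $(z,\zeta)\mapsto\vp(z+e^\zeta h)+|e^\zeta|$ on a vector $(\xi,\eta)\in\mathbb C^n\times\mathbb C$ is at least
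$$-|\xi+\eta e^\zeta h|^2_{\omega(z+e^\zeta h)}+\frac r4|\eta|^2\geq-(1+C\delta)|\xi|^2_{\omega(z)}.$$
Here we used $|\xi+\xi'|^2\leq(1+a)|\xi|^2+(1+a^{-1})|\xi'|^2$ with $a=8C_0r$. Thus, locally in $z$, all these functions become psh after we add a single quadratic function of $z$, whose complex Hessian can be taken at most $(1+2C\delta)\omega$. Their maximum over $|h|\leq 1$ does not depend on $\mathrm{Im}\,\zeta$, and $\log r=\mathrm{Re}\,\zeta$ is pluriharmonic. Kiselman's minimum principle \cite{Ki} therefore gives $\ddb\Psi\geq-(1+2C\delta)\omega$. Replacing $\Psi$ by a sufficiently fine mollification, we obtain a smooth function on the unit ball with
$$|\Psi-\Phi|\leq C_1\tau,\qquad \ddb\Psi\geq-(1+C_1\delta)\omega,$$
where $C_1$ is uniform.

Let $s=8C_0C_1\tau<1$, and let $m$ be the minimum of $\vp-(1-s)\Phi$ on $M$. Center a chart at a point where it is attained, and set
$$w=\vp-(1-s)\Psi+\frac{s}{2C_0}|z|^2.$$
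Since $C_1\delta\leq s/2$, we have $\ddb w\leq\omega_\vp$. Also $w(0)+2C_1\tau\leq\min_{\de B}w$. By Lemma \ref{abp}, the set $\{\vp-(1-s)\Phi\leq m+1\}$ has volume at least $C^{-1}\Lambda^{-2n}e^{-2\Lambda}$. By \eqref{average} it contains a point where $\Phi\leq\vp+1$. At that point
$$m+1\geq-1+s\Phi\geq-1-Cs\Lambda\geq-C.$$
Hence $\Phi\leq(1-s)\Phi\leq\vp-m\leq\vp+C$, which is \eqref{goal}.
\end{proof}

For a smooth function $u$ with $\omega_u\geq0$, write
$$\Theta_u=\omega+\omega_u+\mn\,\de u\wedge\db u.$$
The following is a variant of Cherrier's inequality (\cite{Ch}, \cite[Lemma 2.1]{TW1}).

\begin{lemma}\label{cherrier}
There are uniform constants $p,C>0$ such that every smooth $u$ with $\omega_u\geq0$ satisfies
$$\int_Me^{-pu}\,\Theta_u^n\leq C\int_Me^{-pu}\,\omega_u^n.$$
\end{lemma}
\begin{proof}
For $0\leq k\leq n-1$ put $\alpha_k=\omega_u^k\wedge\omega^{n-k-1}$. Let
$$I_k=\int_Me^{-pu}\,\omega_u^k\wedge\omega^{n-k},\qquad J_k=\int_Me^{-pu}\mn\,\de u\wedge\db u\wedge\alpha_k,$$
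with $I_n$ defined in the same way and $I_k=0$ for $k<0$. Since $d\omega_u=d\omega$, the form $\ddb\alpha_k$ is a sum of products of $\omega_u^k$, $\omega_u^{k-1}$ and $\omega_u^{k-2}$ with fixed smooth forms. By Stokes' formula,
$$p^2J_k-p(I_{k+1}-I_k)=\int_M\ddb(e^{-pu})\wedge\alpha_k=\int_Me^{-pu}\ddb\alpha_k\leq C(I_k+I_{k-1}+I_{k-2}).$$
Take $p=14C$. If $I_j\leq2I_{j+1}$ for all $j<k$, then the last sum is at most $7I_k$, and so $I_{k+1}\geq\frac12I_k+pJ_k$. By induction this holds for every $k$. Thus all the $I_k$ and $J_k$ are bounded by a uniform multiple of $I_n$, and it remains to expand $\Theta_u^n$.
\end{proof}

We also need a version of the Chern-Levine-Nirenberg inequality which is localized to sublevel sets. Let $u\geq0$ be smooth with $\omega_u\geq0$. In a chart, consider the closed form
$$\gamma_u=\ddb e^u+C_0(e^3+1)\beta.$$
Since $\ddb e^u=e^u(\omega_u+\mn\,\de u\wedge\db u-\omega)$, we have
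\begin{equation}\label{gamma}
\Theta_u\leq\gamma_u\leq C\Theta_u\qquad\textrm{on }\{u<3\}.
\end{equation}

\begin{lemma}\label{cln}
Let $1\leq m\leq n$, and let $\Pi\subset\mathbb C^n$ be an $m$-plane which meets $P_1$ and is obtained by fixing $n-m$ coordinates. Let $v$ be a smooth psh function on $\Pi\cap P_2$ with $|v|\leq1$. Then, for $u$ as above, $0\leq a\leq2$ and $0\leq l\leq m$,
$$\int_{\Pi\cap P_1\cap\{u\leq a\}}\gamma_u^{m-l}\wedge(\ddb v)^l\leq C\int_{\Pi\cap P_2\cap\{u<a+1\}}\gamma_u^m.$$
\end{lemma}
\begin{proof}
Choose functions $\eta_0,\ldots,\eta_l$ with values in $[0,1]$, each the product of a fixed cutoff function of $z$ and a fixed cutoff function of $u-a$. We require that $\eta_l=1$ on $P_1\cap\{u\leq a\}$, that $\eta_{j-1}=1$ on the support of $\eta_j$, and that $\eta_0$ is compactly supported in the interior of $P_2\cap\{u<a+1\}$. By \eqref{gamma}, $\pm\ddb\eta_j\leq C\eta_{j-1}\gamma_u$. As $\gamma_u$ is closed,
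\begin{equation*}\begin{split}
\int_\Pi\eta_j\,\gamma_u^{m-j}\wedge(\ddb v)^j&=\int_\Pi v\,\ddb\eta_j\wedge\gamma_u^{m-j}\wedge(\ddb v)^{j-1}\\
&\leq C\int_\Pi\eta_{j-1}\,\gamma_u^{m-j+1}\wedge(\ddb v)^{j-1}.
\end{split}\end{equation*}
Apply this for $j=l,\ldots,1$.
\end{proof}

We now introduce the truncations. Fix a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[1,\infty)$. Note that $s-1\leq\chi(s)\leq s$ for $s\geq0$. Put $u_t=\chi(\vp+t)\geq0$, so that
$$\omega_{u_t}=\chi'\omega_\vp+(1-\chi')\omega+\chi''\mn\,\de\vp\wedge\db\vp>0.$$
Define
$$V_k(t)=\int_M\omega_{u_t}^k\wedge\omega^{n-k},\qquad V(t)=V_n(t),\qquad N_k(t)=\int_{\{\vp\leq2-t\}}\Theta_{u_t}^k\wedge\omega^{n-k}.$$
Then $V(t)=1$ for $t\leq0$, and $V(t)=\int_M\omega_\vp^n$ for $t\geq L\Lambda+1$. Differentiating and integrating by parts,
\begin{equation}\label{derivative}
V_k'(t)=k\int_M\big(\chi'(\vp+t)-1\big)\,\ddb\big(\omega_{u_t}^{k-1}\wedge\omega^{n-k}\big).
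\end{equation}
The integrand vanishes where $\vp\geq1-t$. After expansion, each of its terms contains at most $k-1$ factors of $\omega_{u_t}$. When $k=n$ the derivatives can only fall on $\omega_{u_t}$, so at most $n-2$ such factors remain. Therefore
\begin{equation}\label{leak}
|V_k'|\leq CN_{k-1}\quad(1\leq k\leq n-1),\qquad\qquad |V'|\leq CN_{n-2}.
\end{equation}

We measure the sublevel sets of $\vp$ by their projections. Fix finitely many charts whose polydiscs $P_1$ cover $M$. For a set $I$ of $k$ indices, let $\pi_I:\mathbb C^n\to\mathbb C^{n-k}$ be the projection which forgets the coordinates in $I$. For $0\leq k\leq n-2$, let
$$\sigma_k(t)=\max\,\big|\pi_I\big(P_1\cap\{\vp\leq-t\}\big)\big|,$$
where $|\cdot|$ is Lebesgue measure and the maximum is over the fixed charts and all $I$ with $k$ elements. These functions are nonincreasing and uniformly bounded. The next two lemmas bound $N_k$ in terms of $\sigma_k$, and conversely.

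\begin{lemma}\label{first}
For $0<\theta<1$, $0\leq k\leq n-2$ and all $t$,
$$N_k(t)\leq C_\theta\,\sigma_k(t-2)^\theta\, V(t).$$
\end{lemma}
\begin{proof}
Fix a chart and a set $I$, and let $\sigma>\sigma_k(t-2)$. Let $B'\subset\mathbb C^{n-k}$ be a fixed closed ball containing $\pi_I(P_2)$. The compact set $E=\pi_I(P_1\cap\{\vp\leq2-t\})$ has measure less than $\sigma$. So there is a smooth function $g>0$ on $B'$ with $g\geq\sigma^{-\theta}$ on $E$ and $\|g\|_{L^{1/\theta}}\leq1$. By \cite{CKNS}, the Dirichlet problem
$$(\ddb v)^{n-k}=g\,\beta^{n-k}\ \textrm{ in }B',\qquad v=0\ \textrm{ on }\de B',$$
has a smooth psh solution. Since $1/\theta>1$, Ko\l odziej's estimate \cite{Ko} gives $|v|\leq C_\theta$.

On $\{\vp\leq2-t\}$ we have $u_t\leq2$. Apply Lemma \ref{cln} to $C_\theta^{-1}v\circ\pi_I$, with $m=n$, $l=n-k$ and $a=2$. Together with \eqref{gamma} and Lemma \ref{cherrier}, this gives
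$$\sigma^{-\theta}\int_{P_1\cap\{\vp\leq2-t\}}\Theta_{u_t}^k\wedge\pi_I^*\beta^{n-k}\leq C_\theta\int_{\{u_t<3\}}\Theta_{u_t}^n\leq C_\theta\int_Me^{-pu_t}\omega_{u_t}^n\leq C_\theta V(t).$$
Sum over $I$, using $\beta^{n-k}=\sum_I\pi_I^*\beta^{n-k}$, and over the charts. Finally let $\sigma$ decrease to $\sigma_k(t-2)$.
\end{proof}

\begin{lemma}\label{second}
For $1\leq k\leq n-2$, all $t$, and all integers $T\geq1$,
$$\sigma_k(t+T+L)\leq C\Lambda^k\Big(T^{-k}\sup_{s\geq t}N_k(s)+T\sup_{s\geq t}N_{k-1}(s)\Big).$$
\end{lemma}
\begin{proof}
Put $u=u_{t+T}$ and $w=u/T$. Then $w\geq0$, $\omega_w>0$, and $\{w<1\}\subset\{\vp<1-t\}$. Fix a chart and a set $I$ of $k$ indices. Let $x\in P_1$ satisfy $\vp(x)\leq-t-T-L$. By Lemma \ref{modulus}, $w$ vanishes on the Euclidean ball about $x$ of radius $r=C^{-1}e^{-L\Lambda}$. On the fiber $\Pi$ of $\pi_I$ through $x$, take
$$v(z)=\frac{1}{C\Lambda}\log\big(|z-x|^2+r^2\big),$$
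with $C$ uniform and so large that $|v|\leq1$ on $\Pi\cap P_2$. The form $(\ddb v)^k$ has mass at least $C^{-1}\Lambda^{-k}$ on $\Pi\cap P_1\cap\{|z-x|\leq r\}$. Lemma \ref{cln}, with $m=l=k$ and $a=0$, gives
$$\Lambda^{-k}\leq C\int_{\Pi\cap P_2\cap\{w<1\}}\gamma_w^k.$$
Integrating over the possible values of $\pi_I(x)$ and using \eqref{gamma}, we obtain
\begin{equation}\label{slices}
\sigma_k(t+T+L)\leq C\Lambda^k\int_{\{\vp<1-t\}}\Theta_w^k\wedge\omega^{n-k}.
\end{equation}
Now $\Theta_w\leq2\omega+T^{-1}\omega_u+T^{-2}\mn\,\de u\wedge\db u$, and so
\begin{equation}\label{three}
\Theta_w^k\wedge\omega^{n-k}\leq C\,\Theta_u^{k-1}\wedge\omega^{n-k+1}+CT^{-k-1}\,\Theta_u^k\wedge\omega^{n-k}+T^{-k}\,\omega_u^k\wedge\omega^{n-k}.
\end{equation}
The set $\{\vp<1-t\}$ is covered by $\{\vp\leq2-t-T\}$ and the layers $\{1-s\leq\vp\leq2-s\}$ with $s=t,t+1,\ldots,t+T-1$. On the layer with index $s$ we have $\Theta_u=\Theta_{u_s}$. Hence, for every $j$,
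$$\int_{\{\vp<1-t\}}\Theta_u^j\wedge\omega^{n-j}\leq(T+1)\sup_{s\geq t}N_j(s).$$
This controls the first two terms on the right of \eqref{three}. For the third, note that $\omega_u=\omega_{u_t}$ on $\{\vp\geq1-t\}$. By \eqref{leak},
\begin{equation*}\begin{split}
\int_{\{\vp<1-t\}}\omega_u^k\wedge\omega^{n-k}&=\int_{\{\vp<1-t\}}\omega_{u_t}^k\wedge\omega^{n-k}+V_k(t+T)-V_k(t)\\
&\leq N_k(t)+CT\sup_{s\geq t}N_{k-1}(s).
\end{split}\end{equation*}
Inserting these bounds in \eqref{slices} proves the lemma.
\end{proof}

We can now prove the lower bound in (i). We may assume that $\int_M\omega_\vp^n<\Lambda^{2-n}$. Since $V(0)=1$, there is a largest $t_0\geq0$ with $V(t_0)=\Lambda^{2-n}$. For $s\geq t_0$ and $k\leq n-2$ we then have $\Lambda^kV(s)\leq1$. Combining Lemmas \ref{first} and \ref{second}, we get an inequality in which $\Lambda$ no longer appears:
\begin{equation}\label{recursion}
\sigma_k(t+T+L)\leq C_\theta\Big(T^{-1}\sigma_k(t-2)^\theta+T\,\sigma_{k-1}(t-2)^\theta\Big),\qquad t\geq t_0,\quad 1\leq k\leq n-2.
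\end{equation}
We claim that for $0\leq k\leq n-2$ and every $\kappa\geq0$,
\begin{equation}\label{decay}
\sigma_k(t_0+s)\leq C_\kappa(1+s)^{-\kappa}\qquad\textrm{for all } s\geq0.
\end{equation}
For $k=0$ this follows from \eqref{skoda}, since $t_0\geq0$. Suppose that it holds for $k-1$ with every exponent, and for $k$ with some exponent $\kappa$. The latter is trivially true for $\kappa=0$. Choose $\theta\in(0,1)$ with $\theta\kappa\geq\kappa-\frac12$. Given $s\geq3(L+2)$, apply \eqref{recursion} with $T=\lfloor s/3\rfloor$ and $t=t_0+T+2$. As $t+T+L\leq t_0+s$, we find
$$\sigma_k(t_0+s)\leq C_\theta\Big(T^{-1}\sigma_k(t_0+T)^\theta+T\,\sigma_{k-1}(t_0+T)^\theta\Big)\leq C_\kappa T^{-\kappa-1/2}.$$
Thus the exponent can be raised by $\frac12$ indefinitely, and \eqref{decay} follows.

By \eqref{leak} and Lemma \ref{first} with $\theta=\frac12$,
$$\big|(\log V)'(t)\big|\leq C\,\sigma_{n-2}(t-2)^{1/2}.$$
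By \eqref{decay} with $\kappa=4$, the integral of the right hand side over $[t_0,\infty)$ is uniformly bounded. Hence
$$\int_M\omega_\vp^n=\lim_{t\to\infty}V(t)\geq e^{-C}V(t_0)=e^{-C}\Lambda^{2-n}.$$

For the upper bound, \eqref{skoda} gives $N_0(t)\leq Ce^{-\alpha t}$. So $V_1$ is uniformly bounded by \eqref{leak}, and so is $V$ when $n=2$. If $n\geq3$, then \eqref{derivative} shows that $|V_k'|\leq C\sum_{j<k}V_j$ and $|V'|\leq C\sum_{j\leq n-2}V_j$. By induction $V_k(t)\leq C(1+t)^{k-1}$ for $k\geq1$ and $t\geq0$, and then $V(t)\leq C(1+t)^{n-2}$. Taking $t=L\Lambda+1$ completes the proof of (i).

\section{Proof of the Main Theorem: the examples}

Let $m=n-1\geq2$. The number field $\mathbb Q[X]/(X^{2m}+2)$ has no real embedding. Choosing one embedding from each conjugate pair realizes its ring of integers as a lattice $\Gamma\subset\mathbb C^m$. By Dirichlet's unit theorem there is a unit whose images $\lambda_1,\ldots,\lambda_m$ satisfy
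$$|\lambda_1|<1<|\lambda_j|\quad(2\leq j\leq m),\qquad|\lambda_1\cdots\lambda_m|=1.$$
The matrix $A=\mathrm{diag}(\lambda_1,\ldots,\lambda_m)$ acts as an automorphism of the torus $\mathbb C^m/\Gamma$. Let $M$ be the quotient of $\mathbb C\times(\mathbb C^m/\Gamma)$ by the group generated by
$$(z,w)\mapsto(z+\mn,\,w),\qquad(z,w)\mapsto(z+1,\,Aw).$$
It is a torus bundle over an elliptic curve. Threefolds of this kind go back to Nakamura \cite{Na}. Writing $x=\mathrm{Re}\,z$, the form
$$\omega=\mn\,dz\wedge d\bar z+\sum_{j=1}^m|\lambda_j|^{-2x}\mn\,dw_j\wedge d\bar w_j$$
descends to $M$. Its volume form is a constant multiple of the Euclidean one, and $d\omega^{n-1}=0$. We do not rescale $\omega$ to unit volume, since this only affects the constants.

We regard functions on $M$ as functions on the universal cover $\mathbb C^n$. Write $w'=(w_2,\ldots,w_m)$, and fix $R\geq1$ such that $\{|w_1|\leq R,\ |w'|\leq R\}$ maps onto the torus. For $\ell\geq3$ consider the polydisc
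$$Q_\ell=\big\{|z|\leq1,\ |w_1|\leq R,\ |w_j|\leq e^{-\ell}\ \textrm{ for }2\leq j\leq m\big\}.$$
It is a thin tube around a piece of a complex surface. Its image $K_\ell\subset M$ has volume at most $Ce^{-2(n-2)\ell}$.

On a K\"ahler manifold, the Alexander-Taylor comparison of capacities (see \cite{AT,GZ2}) gives normalized $\omega$-psh functions which are at most $-C^{-1}\ell^{(n-2)/n}$ on such a tube, for $\ell$ large. The next lemma shows that our manifold behaves very differently.

\begin{lemma}\label{shallow}
Every $\omega$-psh function $\vp$ on $M$ with $\sup_M\vp=0$ satisfies
$$\max_{Q_\ell}\vp\geq-C(\log\ell)^2.$$
\end{lemma}
\begin{proof}
Let
$$S(x)=\max\big\{\vp(z,w)\ :\ \mathrm{Re}\,z=x,\ |w_1|\leq R,\ |w'|\leq e^{-\ell}\big\}.$$
Since $\vp$ is periodic in $\mathrm{Im}\,z$, this maximum is attained, $S$ is upper semicontinuous, and $\max_{Q_\ell}\vp\geq S(0)$. For each $w$ the function $\vp(z,w)+2x^2$ is subharmonic in $z$, or identically $-\infty$. It follows that $S(x)+2x^2$ is a finite convex function of $x$.

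Put $\lambda=\min_{j\geq2}|\lambda_j|>1$. Using the deck transformations, we can find a point where $\vp=0$ and
$$\mathrm{Re}\,z=T,\qquad|w_1|\leq R,\qquad|w'|\leq R,\qquad\textrm{with}\quad 0\leq T-\frac{\log\ell}{2\log\lambda}\leq1.$$
Where $\mathrm{Re}\,z=T$, the coefficients of $\omega$ in the directions $w'$ are at most $\lambda^{-2T}\leq1/\ell$. So $\vp+|w'|^2/\ell$ is psh in $w'$ there. By the three circles theorem,
$$h(r)=\max\big\{\vp(z,w)+|w'|^2/\ell\ :\ \mathrm{Re}\,z=T,\ |w_1|\leq R,\ |w'|\leq r\big\}$$
is a convex function of $\log r$. We have $h(R)\geq0$ and $h(2R)\leq4R^2/\ell$. Hence its slope is at most $C/\ell$ for $r\leq R$, and $h(e^{-\ell})\geq-C$. This shows that $S(T)\geq-C$.

Finally we use convexity on $[0,2T]$, together with $S(2T)\leq0$:
$$S(T)+2T^2\leq\tfrac12S(0)+\tfrac12\big(S(2T)+8T^2\big)\leq\tfrac12S(0)+4T^2.$$
Therefore $S(0)\geq-C-4T^2\geq-C(\log\ell)^2$.
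\end{proof}

\begin{lemma}\label{mass}
If $\vp$ is $\omega$-psh and $\omega_\vp^n\geq\mu\, e^{2(n-2)\ell}\omega^n$ on $K_\ell$ for a constant $\mu>0$, then
$$\mu\leq\frac{C(\log\ell)^{2n}}{\ell^{\,n-2}}.$$
\end{lemma}
\begin{proof}
Normalize $\sup_M\vp=0$. Let $U\subset\mathbb C^n$ be the open polydisc about the origin with radii $(4,4R,1,\ldots,1)$, which contains $3Q_\ell$. Choose a quadratic function $\rho$, negative on $U$, with $\ddb\rho\geq\omega$ there. Then $u=\vp+\rho$ is a negative psh function on $U$.

By Lemma \ref{shallow} there is $y\in Q_\ell$ with $u(y)\geq-C(\log\ell)^2$. The polydisc $y+2Q_\ell$ contains $Q_\ell$ and lies in $U$. The sub-mean value inequality on it shows that the mean of $-u$ over $Q_\ell$ is at most $-4^nu(y)$. So for $t=C(\log\ell)^2$, with $C$ large, the set $E=Q_\ell\cap\{u>-t\}$ has at least half the measure of $Q_\ell$. The Monge-Amp\`ere operator is local in the plurifine topology \cite{BT2}, and hence
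$$C^{-1}\mu\leq\int_E\omega_\vp^n\leq\int_{Q_\ell}\big(\ddb\max(u,-t)\big)^n\leq t^n\,\Capa(Q_\ell,U).$$
Here $\Capa$ is the Bedford-Taylor capacity \cite{BT1}. For concentric polydiscs with radii $r_j<R_j$, it is a dimensional constant times $\prod_j(\log(R_j/r_j))^{-1}$. Thus $\Capa(Q_\ell,U)=C\ell^{2-n}$, and the lemma follows.
\end{proof}

To prove (ii) we may assume that $\Lambda$ is large, since otherwise $\vp=0$ will do. Let $\ell=\Lambda/(2n)$. Choose a smooth function $F$ with $0\leq F\leq2(n-2)\ell$, equal to the upper value on $K_\ell$, and with $\int_Me^F\omega^n\leq C$. Let $(\vp,b)$ be the solution of \eqref{mab}. By Lemma \ref{mass},
$$e^b\leq C(\log\ell)^{2n}\ell^{2-n}\leq1.$$
So $\vp$ satisfies \eqref{ma}, and $\int_M\omega_\vp^n\leq Ce^b$ has the required size. This finishes the proof of the Main Theorem.

\medskip
\noindent
{\bf Remark.} \ When $n=3$ the form above has $d\omega^2=0$ and $\ddb\omega\geq0$, so that
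$$\int_M\omega_\vp^3=\int_M\omega^3-3\int_M\mn\,\de\vp\wedge\db\vp\wedge\ddb\omega\leq\int_M\omega^3.$$
Thus the bounded mass property does not imply the positive volume property. On the product of this threefold with the manifold of Xia and Zhang \cite{XZ}, sums of potentials from the two factors realize every volume in $(0,\infty)$. On that product the constant $b$ of Corollary 1 takes every real value.

\section{Proof of Corollary 2}

Part (ii) follows directly from Lemma \ref{mass}. For $j\geq 2$ put $\ell_j=2^j$ and $\mu_j=j^{2n+1}\ell_j^{2-n}$, and define
$$f=1+\sup_{j\geq2}\ \mu_j\,e^{2(n-2)\ell_j}\,1_{K_{\ell_j}}.$$
For $0\leq q<n-2$, the integral of $f\log^q(e+f)$ is at most $C+C\sum_j\mu_j\ell_j^q$, which is finite. If $\omega_\vp^n\geq cf\omega^n$, then Lemma \ref{mass} gives $c\mu_j\leq Cj^{2n}\ell_j^{2-n}$, that is, $c\leq C/j$ for all $j$. So $c$ cannot be positive.

For part (i), let $(M,\omega)$ be arbitrary again. Fix $q>n-2$ and write $H(h)=\int_Mh\log^q(e+h)\,\omega^n$ for $h\geq 0$.

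\begin{lemma}\label{sub}
There is $\delta>0$, depending only on $(M,\omega)$ and $q$, with the following property. For every smooth $h>0$ with $H(h)\leq\delta$ there is a smooth $\rho$ with $\omega_\rho>0$, $\sup_M\rho=0$ and $\omega_\rho^n>h\,\omega^n$.
\end{lemma}
\begin{proof}
Take $\delta\leq1$. Choose a finite smooth partition of unity $\zeta_0,\ldots,\zeta_J$ on $M$ such that $2^{j-1}\leq\log(e+h)\leq2^{j+1}$ on the support of $\zeta_j$. The positive functions $h_j=\zeta_jh+\delta2^{-jq}$ satisfy
$$\sum_jh_j>h,\qquad\log h_j\leq2^{j+1},\qquad\int_Mh_j\,\omega^n\leq(2^q+1)\,\delta\,2^{-jq}.$$
Let $s_j=a\,2^{-j(q-n+2)/n}$, where $a>0$ is chosen so that $\sum_{j\geq0}s_j=1$. By \eqref{mab} we can solve $\omega_{\rho_j}^n=c_jh_j\omega^n$ with $c_j>0$. If $c_j\leq s_j^{-n}$, then the Main Theorem applies to $\rho_j$ with $\Lambda=C_q2^j$, and gives
$$C_q^{-1}2^{-j(n-2)}\leq c_j\int_Mh_j\,\omega^n\leq C_q\,\delta\,2^{-j(n-2)}.$$
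This is impossible when $\delta$ is small. Hence $s_j^nc_j>1$ for all $j$. The function $\rho=\sum_js_j\rho_j$ has $\omega_\rho\geq\sum_js_j\omega_{\rho_j}$, and so $\omega_\rho^n\geq\sum_js_j^nc_jh_j\,\omega^n>h\,\omega^n$. It remains to subtract its supremum.
\end{proof}

From now on constants may also depend on $f$ and $q$. Smooth functions are dense in the Orlicz space $L(\log L)^q$. So we can choose smooth $f_j>0$ which tend to $f$ almost everywhere and are dominated by a function $g$ with $H(g)<\infty$. Solve
$$\omega_{\vp_j}^n=c_jf_j\,\omega^n,\qquad\omega_{\vp_j}>0,\qquad\sup_M\vp_j=0.$$
Choose $\ve>0$ with $H(\ve g)\leq\delta$, and let $\rho$ be given by Lemma \ref{sub} for $h=\ve f_j$. At a minimum of $\vp_j-\rho$ we have $\omega_{\vp_j}\geq\omega_\rho$, and so $c_j>\ve$. If $\omega_G$ is a Gauduchon metric \cite{Ga}, then the arithmetic-geometric mean inequality gives
$$c_j^{1/n}\int_Mf_j^{1/n}\omega^n\leq C\int_M\omega_{\vp_j}\wedge\omega_G^{n-1}=C\int_M\omega\wedge\omega_G^{n-1},$$
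so the $c_j$ are also bounded above. Passing to a subsequence, $c_j\to c>0$, and $\vp_j$ tends to an $\omega$-psh function $\vp$ in $L^1$ and almost everywhere. To pass to the limit in the equation we prove convergence in capacity.

We first show that there are smooth $\omega$-psh functions $\psi_k$ with $\sup_M\psi_k=0$ and
\begin{equation}\label{half}
\psi_k\leq2\vp_k+C.
\end{equation}
By dominated convergence there is a constant $A$ such that for each $k$ we can find a smooth positive $h\geq2^n(c_kf_k-A)$ with $H(h)\leq\delta$. Let $\psi_k$ be the corresponding function from Lemma \ref{sub}. Let $m$ be the minimum of $\vp_k-\frac12\psi_k$. In a chart centered at a minimum point, put $w=\vp_k-\frac12\psi_k+(2C_0)^{-1}|z|^2$. Then $\ddb w+\frac12\omega_{\psi_k}\leq\omega_{\vp_k}$. Wherever $\ddb w\geq0$, it follows that
$$(\ddb w)^n\leq\omega_{\vp_k}^n-2^{-n}\omega_{\psi_k}^n\leq A\omega^n.$$
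By Lemma \ref{abp}, we have $\vp_k\leq\vp_k-\frac12\psi_k\leq m+1$ on a set of volume at least $C^{-1}$. Then \eqref{skoda} gives $m\geq-C$, which proves \eqref{half}.

Now fix $0<s<\frac12$. The volume of the compact set $E=\{\vp_j\leq\vp_k-s\}$ tends to zero as $j,k\to\infty$. Since $f_j\leq g$, for large $j$ and $k$ there is a smooth $h>0$ with $H(h)\leq\delta$ and $h\geq s^{-n}c_jf_j$ on $E$. Let $\rho$ be given by Lemma \ref{sub} for this $h$, and set
$$v=(1-2s)\vp_k+s\psi_k+s\rho.$$
By \eqref{half}, $v\leq\vp_k+Cs$. At a minimum point of $\vp_j-v$ we have $\omega_{\vp_j}\geq\omega_v\geq s\omega_\rho$, and hence $c_jf_j>s^nh$. So this point is not in $E$, and the minimum is at least $-Cs$. As $\vp_k\leq0$, we conclude that
$$\vp_j\geq\vp_k+s(\psi_k+\rho-C).$$

Let $\Capa$ denote the sum of the Bedford-Taylor capacities in our fixed charts. For $\omega$-psh $\psi$ with $\sup_M\psi=0$, the Chern-Levine-Nirenberg inequality gives $\Capa\{\psi<-t\}\leq C/t$. Therefore, for small $s$ and all large $j$ and $k$,
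$$\Capa\{\vp_j<\vp_k-\sqrt s\}\leq C\sqrt s.$$
The roles of $j$ and $k$ can be exchanged. So a subsequence of $(\vp_j)$ converges uniformly outside open sets of arbitrarily small capacity. Since $\limsup_j\vp_j=\vp$ outside a pluripolar set \cite{BT1}, this subsequence converges to $\vp$ in capacity.

For $t>0$ put $v_j=\max(\vp_j,-t)$ and $v=\max(\vp,-t)$. These functions are bounded independently of $j$, and $v_j\to v$ in capacity. Hence $(v_j+t)\,\omega_{v_j}^n\to(v+t)\,\omega_v^n$ weakly (\cite{Xi}, see also \cite[Chapter 4]{GZ2}). On the other hand,
$$(v_j+t)\,\omega_{v_j}^n=(v_j+t)\,c_jf_j\,\omega^n\longrightarrow(v+t)\,cf\,\omega^n$$
by dominated convergence. Thus $\omega_v^n=cf\omega^n$ on $\{\vp>-t\}$. Letting $t\to\infty$ gives $\omega_\vp^n=cf\omega^n$, and Corollary 2 is proved.

\end{document}
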